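\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGaL}{\mathrm{P}\Gamma\mathrm{L}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title{Double transitivity on the boundary of a tree is a local property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a locally finite tree in which every vertex has at least three neighbours. We prove that there is an integer $s$ such that every closed locally $s$-arc-transitive subgroup of $\Aut(T)$ is $2$-transitive on the boundary of $T$. Thus double transitivity on the boundary is equivalent to the $2$-by-block-transitivity of two finite permutation groups. If the vertex degrees are $p^a+1$ and $p^b+1$ for a prime $p$, then $s=10$ suffices, and $s=9$ does not suffice in general. The groups are not assumed to be discrete or vertex-transitive, and their local actions are not prescribed.
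\end{abstract}

\section{Introduction}

Throughout, $T$ is a locally finite tree that is \textbf{thick}: all vertices have degree at least $3$. For $G\le\Aut(T)$, the pointwise stabilizer of vertices $x_1,\dots,x_k$ is denoted $G(x_1,\dots,x_k)$. An \textbf{$s$-arc} in a graph is a walk $(x_0,\dots,x_s)$ without backtracking, and $G$ is \textbf{locally $s$-arc-transitive} if every $G(x)$ is transitive on the $s$-arcs starting at $x$. A closed subgroup of $\Aut(T)$ is \textbf{boundary-$2$-transitive} if it is $2$-transitive on the set $\partial T$ of ends. This holds exactly when it is locally $s$-arc-transitive for all $s$ \cite[Lemma~3.1.1]{BM}. Examples include the simple algebraic groups of rank $1$ over non-archimedean local fields and the complete Kac--Moody groups of rank $2$ over finite fields. Every boundary-$2$-transitive group has a cocompact topologically simple normal subgroup \cite[Proposition~3.1.2]{BM} and is of type I \cite{HM}.

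Following Reid \cite{R1}, call an action \textbf{$2$-by-block-transitive} if it preserves a partition into at least two blocks and is transitive on ordered pairs of points from different blocks. Call it \textbf{block-faithful} if the group acts faithfully on the set of blocks. The sphere $S(x,k)$ of radius $k$ about a vertex $x$ has one block for each neighbour of $x$. Boundary-$2$-transitivity then asks that $G(x)$ be $2$-by-block-transitive on $S(x,k)$ for every $x$ and every $k$. With this application in mind, Reid classified the finite block-faithful $2$-by-block-transitive actions. The actions on spheres are rarely block-faithful, however, and it is conceivable that transitivity could fail for the first time at an arbitrarily large radius. We show that it cannot.

\begin{thm}\label{thm:main}
For every thick locally finite tree $T$ there is an integer $s(T)$ such that every closed locally $s(T)$-arc-transitive subgroup of $\Aut(T)$ is boundary-$2$-transitive.
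\end{thm}

Most of the work concerns the trees that carry the algebraic and Kac--Moody examples. For these we find the optimal uniform constant.

\begin{thm}\label{thm:ten}
Suppose that the vertex degrees of $T$ are $p^a+1$ and $p^b+1$ for a prime $p$. Then every closed locally $10$-arc-transitive subgroup of $\Aut(T)$ is boundary-$2$-transitive.
\end{thm}

The number $10$ cannot be lowered. The group ${}^2\mathrm{F}_4(q)$ is locally $9$-arc-transitive on the incidence graph of its generalized octagon, and it lifts to a discrete group on the tree with degrees $q+1$ and $q^2+1$.

The \textbf{$k$-closure} of $G$ consists of the automorphisms of $T$ that agree with some element of $G$ on each ball of radius $k$; see \cite{BEW}.

\begin{cor}\label{cor:local}
Let $x,y$ be adjacent vertices of $T$ and let $2k\ge s(T)$. For a closed subgroup $G$ of $\Aut(T)$, the following are equivalent:
\begin{enumerate}[(i)]
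\item $G$ is boundary-$2$-transitive;
\item $G(x)$ and $G(y)$ are $2$-by-block-transitive on $S(x,k)$ and $S(y,k)$ respectively;
\item the $k$-closure of $G$ is boundary-$2$-transitive.
\end{enumerate}
In particular, the boundary-$2$-transitive groups form an open subset of the Chabauty space of $\Aut(T)$.
\end{cor}

\begin{cor}\label{cor:graphs}
Let $\Lambda$ be a connected locally finite graph with all degrees at least $3$, and let $T$ be its universal cover. If $\Aut(\Lambda)$ is locally $s(T)$-arc-transitive, then $\Lambda$ is a tree.
\end{cor}

The remarks below place these results in the literature.

\begin{rem} \
\begin{enumerate}[(1)]
\item For groups with finite vertex stabilizers, bounds on $s$ were proved by Tutte \cite{Tu} (vertex-transitive of degree $3$, $s\le5$), Weiss \cite{W2} (vertex-transitive, $s\le7$) and van Bon and Stellmacher \cite{BS} (the general case, $s\le9$); see also the classification of weak $(B,N)$-pairs \cite{DS}. The methods of that theory rely on finiteness, for instance on the fact that a nontrivial finite $p$-group has nontrivial centre. Our theorems are the counterpart of \cite{BS} for arbitrary vertex stabilizers, and their proofs do not use these results. For trees outside Theorem~\ref{thm:ten}, our proof gives no explicit value of $s(T)$, and we do not know whether $10$ always suffices.

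\item For nondiscrete groups, local criteria were known for particular local actions. They cover vertex-transitive groups in degree $3$ \cite{DjM}, local actions with nonabelian simple point stabilizers \cite[Proposition~3.3.1]{BM}, \cite[Theorem~F]{Ra}, and vertex-transitive groups whose local action contains an alternating group of degree at least $6$ \cite[Corollary~E]{Ra}; see also \cite[Proposition~3.1]{Tr}. Caprace and Radu \cite{CR} showed that boundary-$2$-transitivity is Chabauty-closed. Reid \cite{R2} observed that it holds for $G$ if and only if it holds for all the $k$-closures of $G$.

\item Like Weiss \cite{W1}, we study the groups that fix all neighbours of the vertices of an arc. In place of their centres we use their homomorphisms to $\Fb_p$. A failure of transitivity gives a homomorphism that can be read off at either end of a long arc, and we show that such a homomorphism cannot be carried far along the arc. The classification of finite simple groups enters only through Lemma~\ref{lem:finite}, which uses the list of finite $2$-transitive groups and the main theorem of \cite{R1}.
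\end{enumerate}
\end{rem}

\paragraph{Structure of article}
Section~2 fixes notation and collects the facts about finite groups. In Section~3 we first treat the degrees of Theorem~\ref{thm:ten}, and then show by a limiting argument that all other degrees cause no difficulty. The results stated above are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}

\subsection{Generalities on groups acting on trees}

The bipartition of $T$ divides its vertices into two \textbf{types}. Suppose $G$ is locally $s$-arc-transitive with $s\ge1$. Then $G$ is locally $s'$-arc-transitive for $s'\le s$, and is transitive on the $s$-arcs starting at vertices of a given type. In particular the vertices of type $i\in\{0,1\}$ have a common degree $q_i+1$. Passing to the closure of $G$, or to its type-preserving subgroup, does not change the group induced by $G(x)$ on any ball about $x$. So from now on $G$ is closed and type-preserving.

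\begin{lem}\label{lem:normal}
In a $2$-by-block-transitive action, a normal subgroup that moves some block is transitive.
\end{lem}

\begin{proof}
Lying in the same orbit of the subgroup is an invariant equivalence relation. It holds for one pair of points from different blocks, hence for all such pairs, hence for all pairs. (Compare \cite[Lemma~2.3]{R1}.)
\end{proof}

Let $N(x)$ be the set of neighbours of $x$. Let $F(x)$ be the group induced by $G(x)$ on $N(x)$, let $K(x)$ be the kernel of this action, and let $P(x,w)$ be the stabilizer in $F(x)$ of $w\in N(x)$. Put
\[
Q(x)=\langle K(x)\cap K(w)\mid w\in N(x)\rangle .
\]
Given an arc $(x_i)$, which we extend arbitrarily when necessary, put
\[
Q[i,i]=Q(x_i),\qquad Q[i,j]=K(x_i)\cap\dots\cap K(x_j)\quad(i<j).
\]
We use the following facts without comment. The group $Q[i,j]$ fixes $x_{i-1},\dots,x_{j+1}$, and the kernels of its actions on $N(x_{i-1})$ and $N(x_{j+1})$ are $Q[i-1,j]$ and $Q[i,j+1]$. The groups $Q[i,j]$ and $Q[i+1,j+1]$ normalize each other, so their commutator lies in $Q[i,j+1]$.

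\begin{lem}\label{lem:product}
Let $i'\le i\le j\le j'$. Suppose that $Q[k+1,j]$ and $Q[k+1,j']$ induce the same group on $N(x_k)$ whenever $i'\le k<i$. Then $Q[i,j]=Q[i',j]\,Q[i,j']$.
\end{lem}

\begin{proof}
An element of $Q[i,j]$ can be brought into $Q[i',j]$ by multiplying it successively by elements of $Q[k+1,j']$, for $k=i-1,\dots,i'$.
\end{proof}

\subsection{Finite $2$-transitive groups of degree $p^a+1$}

We write $\Phi(R)$ for the Frattini subgroup of $R$, and $O^p(R)$ for the smallest normal subgroup of $p$-power index.

\begin{lem}\label{lem:finite}
Let $q>1$ be a power of the prime $p$, let $F$ be a $2$-transitive group of degree $q+1$, and let $P$ be a point stabilizer, acting on the other $q$ points.
\begin{enumerate}[(i)]
\item Suppose $F$ has a $2$-by-block-transitive action that induces the given action on blocks. If the block size is a power of $p$, then it is $1$.
\item Every homomorphism $P\to\Fb_p$ extends to $F$.
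\item Let $R$ be a transitive normal subgroup of $P$ with $O^p(R)$ intransitive. Then one of the following holds.
\begin{enumerate}[(a)]
\item $R$ is a regular $p$-group, $P$ is irreducible on $R/\Phi(R)$, and $P/R$ has cyclic Sylow $p$-subgroups and a normal $p$-complement. If moreover $|\Phi(R)|=p$ and $p$ divides $|P:R|$, then $R\cong Q_8$.
\item $q=8$, $F$ is affine, $P$ is a $2$-group, and $R$ is $Q_8$ or $SD_{16}$.
\item $q=27$, $F=\PGaL_2(8)$, $P=C_9\rtimes C_6$ and $|P:R|\le2$.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
The classification of finite $2$-transitive groups (see \cite[\S7.7]{DM} and \cite[Appendix~1]{Li}) leaves the following possibilities.
\begin{enumerate}[(A)]
\item $F$ is affine. Then $q+1$ is a Fermat prime and $P=C_q$; or $q=2^k-1$ is prime and either $C_q\le P\le C_q\rtimes C_k$ or $P=\mathrm{SL}_k(2)$; or $q=8$ and $P$ is one of $C_8$, $Q_8$, $SD_{16}$, $\mathrm{SL}_2(3)$, $\mathrm{GL}_2(3)$.
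\item The socle $S$ of $F$ is a simple group $\PSL_2(r)$, $\mathrm{PSU}_3(r)$, ${}^2\mathrm{B}_2(r)$ or ${}^2\mathrm{G}_2(r)$ in its natural action, where $r$ is a power of $p$.
\item $F=\PGaL_2(8)$, of degree $28$.
\item The socle $S$ is $\mathrm{Alt}(q+1)$ with $q\ge5$, or $\mathrm{M}_{11}$ or $\mathrm{M}_{12}$ of degree $12$, or $\mathrm{M}_{24}$, or $\mathrm{Sp}_6(2)$ of degree $28$.
\end{enumerate}

(i) By \cite[Theorem~1.3]{R1}, a finite block-faithful $2$-by-block-transitive action with blocks of size $b>1$ is of one of three kinds. The action on blocks is that of a group with socle $\PSL_{d}(r)$, $d\ge3$, on projective space; or it is that of $\mathrm{M}_{11}$ on $11$ points; or it is as in (B), and $b$ divides the order of the multiplicative group of the underlying field. Only the third kind occurs in our list, and there $b$ is prime to $p$.

(ii) In case (A), $P$ is a quotient of $F$. Otherwise $F=SP$, where $S$ is the socle, and it suffices to see that $P\cap S$ has no quotient of order $p$. This is clear in (C) and (D). In (B), the group $P\cap S$ is an extension of the root group $R_0=O_p(P)$ by a torus, which acts nontrivially and irreducibly on $R_0/\Phi(R_0)$.

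(iii) In case (D), and when $P=\mathrm{SL}_k(2)$ with $k\ge3$, the group $P$ has a transitive nonabelian simple socle, so there is no such $R$. Case (C), and the cases of (A) in which $P$ is a $2$-group, can be read off directly. In all other cases $R_0=O_p(P)$ is regular and $P$ is irreducible on $R_0/\Phi(R_0)$. A nontrivial $p'$-element of $P$ acts nontrivially on $R_0/\Phi(R_0)$. So if $O^p(R)\neq1$, then $O^p(R)\ge[R_0,O^p(R)]=R_0$, which is impossible. Thus $R=R_0$. In (B), the quotient $P/R$ is an extension of a cyclic $p'$-group by a cyclic group. Also $|\Phi(R)|=p$ occurs there only for $\mathrm{PSU}_3(p)$ with $p$ odd, where $|P:R|$ divides $2(p^2-1)$. The remaining assertions in case (A) are immediate.
\end{proof}

\section{Groups that are transitive on long arcs}

\subsection{Kernels of the local actions}

We assume the following until the end of Section~\ref{sec:bound}.

\begin{hyp}\label{hyp}
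The numbers $q_0$ and $q_1$ are powers of the prime $p$, and $G$ is locally $10$-arc-transitive.
\end{hyp}

A \textbf{character} will mean a continuous homomorphism to the additive group $\Fb_p$. An element $t$ that normalizes a group acts on its characters by $(t\eta)(g)=\eta(t\inv gt)$.

\begin{lem}\label{lem:base}
Let $x$ be a vertex.
\begin{enumerate}[(i)]
\item $Q(x)=(K(x)\cap K(v))(K(x)\cap K(w))$ for all distinct $v,w\in N(x)$.
\item $Q(x)$ is transitive on each block of $S(x,5)$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G(x)$ is $2$-by-block-transitive on $S(x,5)$. Hence $F(x)$ is $2$-by-block-transitive on the set of $K(x)$-orbits, with block size a power of $p$. By Lemma~\ref{lem:finite}(i), $K(x)$ is transitive on each block of $S(x,5)$. Applying this at $v$, we see that $K(v)$ is transitive on $N(x)\setminus\{v\}$. Since $K(v)$ centralizes $K(x)/(K(x)\cap K(v))$, it normalizes the product in (i). That product is therefore independent of $w$, and (i) follows.

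Suppose (ii) fails. Then the set of $Q(x)$-orbits on $S(x,5)$ has a $2$-by-block-transitive quotient $\Delta=\bigsqcup_{v\in N(x)}\Delta_v$ in which $|\Delta_v|>1$ and $G(x,v)$ is primitive on $\Delta_v$. The normal subgroup $H=\langle K(v)\mid v\in N(x)\rangle$ of $G(x)$ centralizes $K(x)/Q(x)$, and it is transitive on $\Delta$ by Lemma~\ref{lem:normal}. So $H(v)$ and $K(x)$ induce commuting transitive groups on $\Delta_v$. These are regular, and so they are normal $p$-subgroups of a primitive group. Hence both equal its socle $V$, which is elementary abelian.

Put $A=HK(x)$ and let $\chi\colon A(v)\to V$ be the action on $\Delta_v$. The restriction of $\chi$ to $K(x)$ is $A$-invariant, and $|A:A(v)|\equiv1\pmod p$. So the transfer $\tau\colon A\to V$ of $\chi$ agrees with $\chi$ on $K(x)$. By Lemma~\ref{lem:finite}(ii) for the $2$-transitive group $A/K(x)$, the homomorphism $\chi-\tau$ extends to $A$, and hence so does $\chi$. Let $M$ be the intersection of the kernels of all characters of $A$. Then $M$ is normal in $G(x)$ and moves some block, while $M(v)$ is trivial on $\Delta_v$. This contradicts Lemma~\ref{lem:normal}.
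\end{proof}

For $w\in N(x)$, let $\Gamma(x,w)$ be the group induced by $Q(w)$ on $N(x)$. We abbreviate it to $\Gamma_w$ when $x$ is understood. It is normal in $P(x,w)$, and it is transitive on $N(x)\setminus\{w\}$ by Lemma~\ref{lem:base}(ii).

\begin{defn}
Let $n$ be the supremum of the integers $k$ such that, for every arc, $Q[1,k]$ induces $\Gamma(x_0,x_1)$ on $N(x_0)$.
\end{defn}

By Lemma~\ref{lem:base}(i) we have $n\ge2$. If $n=\infty$, then the stabilizer of every arc is transitive on its extensions by one vertex, so $G$ is boundary-$2$-transitive. \emph{We assume that $n$ is finite, and reach a contradiction in Proposition~\ref{prop:infinite}.}

By Lemma~\ref{lem:product},
\begin{equation}\label{eq:product}
Q[i,j]=Q[i',j]\,Q[i,j']\qquad\text{if } i'\le i\le j\le j' \text{ and } j'-i'\le n.
\end{equation}
Also $Q(x_0)$ is transitive on the $(n+1)$-arcs that begin with $(x_0,x_1)$. Consequently
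\begin{equation}\label{eq:full}
G(x_0,\dots,x_{n+1}) \text{ induces } P(x_0,x_1) \text{ on } N(x_0).
\end{equation}

\subsection{Characters and relays}

Let $x=x_0$ and $w=x_1$. For $0\le d\le n$, let $D^d_w=D^d_w(x)$ be the space of characters of $Q(x)$ that vanish on $Q[0,d]$. It is finite, and it does not depend on the choice of $x_2,\dots,x_d$, because $Q(x)$ is transitive on these choices. An element of $D^d_w\setminus D^{d-1}_w$ has \textbf{depth} $d$. Note that $D^1_w(x)$ is the space of characters of $\Gamma(w,x)$.

The action of $Q(w)$ on the characters of $Q(x)$ factors through $\Gamma_w$. We have
\begin{align}
D^a_v\cap D^b_w&=0 &&\text{if } v\ne w \text{ and } a+b\le n, \label{eq:disjoint}\\
(t-1)D^d_w&\subseteq D^{d-1}_w &&\text{if } t\in\Gamma_w \text{ and } d\ge1. \label{eq:unipotent}
\end{align}
The first statement follows from (\ref{eq:product}). For the second, lift $t$ to $Q[1,d]$, which centralizes $Q[0,d-1]/Q[0,d]$.

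A character $\eta$ of $Q(x)$ is \textbf{$d$-stable towards $w$} if $(t-1)\eta\in D^d_w$ for all $t\in\Gamma_w$. In that case, by (\ref{eq:unipotent}), the map $t\mapsto(t-1)\eta$ induces a homomorphism $\Gamma_w\to D^d_w/D^{d-1}_w$. An element of $D^1_v$ is fixed by $\Gamma_v$, so if it is $d$-stable towards one $w\ne v$, it is $d$-stable towards all of them. We call it \textbf{tight} if this holds with $d=1$.

\begin{lem}\label{lem:tight}
Let $0\ne\chi\in D^1_v(x)$ be $d$-stable towards $w\neq v$, where $d\ge1$. Suppose that $D^d_v\cap D^d_w=0$, as holds when $2d\le n$. Then $\chi$ is tight, and $\Gamma_w$ is elementary abelian and regular on $N(x)\setminus\{w\}$. The map $t\mapsto(t-1)\chi$ embeds $\Gamma_w$ in $D^1_w$. Its nonzero values are $G(x)$-conjugates of $\chi$ and lie in a single $P(w,x)$-orbit.
\end{lem}

\begin{proof}
Let $t\in\Gamma_w$. If $tv=v$, then $(t-1)\chi\in D^1_v\cap D^d_w=0$. Otherwise choose $t'\in\Gamma_v$ with $t'tv=w$. Then
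\[
t't\chi-(t-1)\chi=(t'-1)t\chi+\chi\in D^d_w\cap D^d_v=0,
\]
so $(t-1)\chi=t't\chi\in D^1_w$. Thus $t\mapsto(t-1)\chi$ is a homomorphism to $D^1_w$ whose kernel is the stabilizer of $v$. A normal point stabilizer is trivial. Finally, an element of $G(x)$ that maps one nonzero element of $D^1_w$ to another fixes $w$, by (\ref{eq:disjoint}).
\end{proof}

If $\chi\in D^1_u$ is tight and $u,v,w$ are distinct, we can choose $t\in\Gamma_v$ with $tu=w$, which gives
\begin{equation}\label{eq:spread}
\chi=t\chi-(t-1)\chi\in D^1_w+D^1_v.
\end{equation}

Now let $(y,u,v)$ be an arc and $X\in D^2_u(y)$. There is a unique $\chi\in D^1_v(u)$ that agrees with $X$ on $K(y)\cap K(u)$. We call it the \textbf{leading character} of $X$ at $v$. It vanishes exactly when $X\in D^1_u(y)$. It is tight, since $X$ is $Q(y)$-invariant. For $g\in Q(y)$ and $t\in Q(u)$, evaluating $X$ and $\chi$ at $t\inv gtg\inv$ gives
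\begin{equation}\label{eq:pairing}
((t-1)X)(g)=((g\inv-1)\chi)(t).
\end{equation}

\begin{defn}
Let $1\le k<r\le n$. A \textbf{relay} of \textbf{level} $k$ and \textbf{length} $r$ consists of an arc $(x_0,\dots,x_r)$ and a $Q[k+1,r]$-invariant character $\psi$ of $Q[k,r]$ that vanishes on $Q[0,r]$ but not on $Q[1,r]$. Its \textbf{type} is the type of $x_0$. For $1\le i\le k$ and $i\le j\le r$, use (\ref{eq:product}) to define a function $\psi_{i,j}$ on $Q[i,j]$ by
\[
\psi_{i,j}(ab)=\psi(b)\qquad(a\in Q[0,j],\ b\in Q[i,r]).
\]
\end{defn}

The functions $\psi_{i,j}$ are compatible with restriction, but they need not be characters. A relay restricts to a relay of each smaller level. A character of depth $d\ge2$, with its arc read backwards, restricts to a relay of level $d-1$ and length $d$.

\begin{lem}\label{lem:extend}
Let $\psi$ be a relay of level $k$ and length $r$.
\begin{enumerate}[(i)]
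\item $\psi_{1,1}$ is a character.
\item If $i<k$, $i<j$ and $\psi_{i,j}$ is a $Q[i+1,r]$-invariant character, then $\psi_{i+1,j}$ is a character. In particular, if $k\ge2$ and $\psi_{1,1}$ is tight, then $\psi_{2,2}$ is a character.
\item If $\psi_{i,i}$ is a character, then it lies in $D^i_{x_{i-1}}\setminus D^{i-1}_{x_{i-1}}$ and is $(r-i)$-stable towards $x_{i+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds because $Q[0,1]$ is normal in $Q[1,1]$. For (ii), we have $Q[i+1,j]=Q[i,j]Q[i+1,r]$, with the first factor normal. The characters $\psi_{i,j}$ and $\psi$ of the two factors agree on their intersection, and the first is invariant. So they have a common extension, which must be $\psi_{i+1,j}$. For (iii), the depth is clear from the definition. The group $Q[i+1,r]$ induces all of $\Gamma(x_i,x_{i+1})$, and it fixes the restriction of $\psi_{i,i}$ to $Q[i,r]$.
\end{proof}

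\begin{lem}\label{lem:exists}
Let $(x_0,\dots,x_{n+1})$ be an arc with $Q[0,n]Q[1,n+1]\ne Q[1,n]$. Then $(x_0,\dots,x_n)$ carries a relay of level $n-1$ that vanishes on $Q[n-1,n+1]$.
\end{lem}

Such arcs exist by the definition of $n$, and the condition is unchanged if the arc is reversed.

\begin{proof}
Let $\pi$ be a homomorphism from $Q[1,n]$ onto a finite simple group $S$ that is trivial on $Q[0,n]Q[1,n+1]$. Suppose that $|S|\ne p$. Extend $\pi$ to $Q[1,1]$ so that it is trivial on $Q[0,1]$. Let $\Sigma$ be a Sylow pro-$p$ subgroup of $Q[2,n+1]$; it is transitive on $N(x_1)\setminus\{x_2\}$.

We show by downward induction that $\Sigma$ fixes the restriction of $\pi$ to $Q[1,j]$. This is clear for $j=n$. Suppose it holds for $j+1$, and let $t\in\Sigma$. Then $\pi$ and $t\pi$ agree on the normal subgroup $Q[1,j+1]$ of $Q[1,j]$, which maps onto $S$. So they differ by a homomorphism $\delta_t$ from $Q[1,j]/Q[1,j+1]$ to the centre of $S$. As $\Sigma$ centralizes this quotient, $t\mapsto\delta_t$ is a homomorphism from $\Sigma$ to a $p'$-group, and hence it is trivial. Taking $j=1$, we find that $\pi$ is trivial on all $\Sigma$-conjugates of $Q[0,1]$, contrary to Lemma~\ref{lem:base}(i).

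So the original $\pi$ is a character of $Q[1,n]$. Extend it instead to a character of $Q[n,n]$ vanishing on $Q[n,n+1]$, and restrict this to $Q[n-1,n]$.
\end{proof}

\subsection{The structure of the local actions}

\begin{lem}\label{lem:four}
We have $n\ge4$.
\end{lem}

\begin{proof}
Suppose $n\le3$. It suffices to show that every $\Gamma(x,w)$ is regular on $N(x)\setminus\{w\}$. For then $Q(x_0)\cap G(x_4)=Q[0,3]$, which is transitive on $N(x_4)\setminus\{x_3\}$ by Lemma~\ref{lem:base}(ii), and so $n\ge4$.

If $n=2$, Lemma~\ref{lem:exists} gives relays of length $2$ of both types. For each of them $\psi_{1,1}$ is tight, and regularity follows from Lemma~\ref{lem:tight}.

Let $n=3$. We claim that there is a nonzero $X\in D^2_v(y)\cap D^2_w(y)$ for some arc $(v,y,w)$. If not, take the relay $\psi$ of Lemma~\ref{lem:exists}. Then $\psi_{1,1}$ is tight by Lemma~\ref{lem:tight}, and $\psi_{2,2}$ is such an $X$ after all.

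By (\ref{eq:disjoint}), $X\notin D^1_w$. So $X$ has a nonzero tight leading character, and $\Gamma(w,y)$ is regular. The map $t\mapsto(t-1)X$ is a homomorphism from $\Gamma_w=\Gamma(y,w)$ to $D^1_w$, and it is nontrivial by (\ref{eq:pairing}) and Lemma~\ref{lem:tight}. By (\ref{eq:disjoint}), its kernel $M_w$ contains every $t$ with $tX\in D^2_v$. In particular $M_w$ contains the stabilizer of $v$. Hence $M_w$ is intransitive, and so is $O^p(\Gamma_w)$.

Suppose $\Gamma_w$ is not regular. By Lemma~\ref{lem:finite}(iii) it is $SD_{16}$ or $C_9\rtimes C_6$, and accordingly $M_w$ contains $\Phi(\Gamma_w)=C_4$ or $O^3(\Gamma_w)=D_{18}$. The same holds for the analogous subgroup $M_v$ of $\Gamma_v$. So $\langle M_v,M_w\rangle$ contains $C_3^2\rtimes C_4$ or $\PSL_2(8)$, and is transitive on $N(y)$. Therefore $X\in D^2_u$ for every $u\in N(y)$. But then $tX\in D^2_v$ for all $t\in\Gamma_w$, so $M_w=\Gamma_w$, a contradiction.
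\end{proof}

\begin{lem}\label{lem:structure}
The types can be numbered so that the following holds. Let $(y,u,v)$ be an arc with $y$ of type $0$, and put $R=\Gamma(y,u)$, $P_0=P(y,u)$, $U=\Gamma(u,y)$ and $P_1=P(u,y)$.
\begin{enumerate}[(i)]
\item The pairs $(P_0,R)$ and $(P_1,U)$ are as in Lemma~\ref{lem:finite}(iii)(a), and $U$ is elementary abelian.
\item $|\Phi(R)|\le q_1$. If $P_0$ centralizes $R/\Phi(R)$, then $q_1=2$. If $q_1=2$, then $R\not\cong Q_8$.
\item Let $w\in N(y)\setminus\{u\}$. Every element of $D^1_v(u)$ is the leading character of an element of $D^2_u(y)$ that is $2$-stable towards $w$. In particular it is tight.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a relay $\psi$ of level $2$ whose length $r$ is minimal, and let its type be $0$. We may take $(x_0,x_1,x_2,x_3)=(v,u,y,w)$. By minimality, no character has depth $d$ with $3\le d<r$. So $\psi_{1,1}$ is $2$-stable, and hence tight, and $U$ is elementary abelian and regular. For the same reason $X=\psi_{2,2}\in D^2_u(y)$ is $2$-stable towards $w$.

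Let $\mathcal X$ be the space of tight characters of $R$. By (\ref{eq:disjoint}), for $t\in\Gamma_w$ the character $tX$ determines the vertex $tu$. The orbit $\Gamma_wX$ lies in $X+D^2_w$, and by (\ref{eq:unipotent}) the group $\Gamma_w$ induces a $p$-group on it. So $R$ is a $p$-group. Taking leading characters and using Lemma~\ref{lem:tight}, we get
\begin{equation}\label{eq:count}
q_0\le|D^2_w|\le q_1|\mathcal X|,\qquad q_1\le|\mathcal X|.
\end{equation}
Lemma~\ref{lem:tight} also shows that every nonzero $P_0$-orbit in $\mathcal X$ contains all nonzero elements of a subspace of order $q_1$.

We next exclude cases (b) and (c) of Lemma~\ref{lem:finite}(iii) for $R$. In case (c), $R$ has nine characters, and $P_0/R\cong C_2$ acts on them with eigenvalues $1$ and $-1$. Each tight character is conjugate to its negative. So $|\mathcal X|\le3$, contrary to (\ref{eq:count}). In case (b), $R$ has four characters and $P_0$ is a $2$-group, so $q_1=2$.

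Suppose, more generally, that $q_1=2$ and that $R$ is $Q_8$ or $SD_{16}$. Then $N(y)$ is an affine plane of order $3$. For $c\in N(y)$, let $\beta_c$ be the nonzero element of $D^1_c$, and let $t_c\in\Phi(\Gamma_c)$ be the reflection in the point $c$. By (\ref{eq:unipotent}), $t_c$ is trivial on $D^2_c$. If $0\neq X'\in D^2_{c'}$ is $2$-stable towards $c\ne c'$, then $(t_c-1)X'$ is nonzero and lies in $D^1_c$, so it equals $\beta_c$. Let $\{u,w,c\}$ be a line. Since $t_uX=X$, the character $X$ is $2$-stable towards $c$ as well as $w$. It follows that
\[
t_ct_ut_wX=X+\beta_w+\beta_u+\beta_c .
\]
The left side lies in $D^2_u$. So $\beta_u+\beta_w+\beta_c$ lies in $D^2_u$, and by symmetry in $D^2_w$; hence it is zero. This holds for every line. Adding the relations for the four lines through $u$ and for three parallel lines gives $\beta_u=0$, which is absurd.

This proves (i). The leading characters at $v$ of those elements of $D^2_u(y)$ that are $2$-stable towards $w$ form a nonzero subspace of $D^1_v(u)$. It is $P(v,u)$-invariant by (\ref{eq:full}), so (iii) follows from irreducibility. Now $|\mathcal X|=|R:\Phi(R)|$, and (ii) follows from (\ref{eq:count}) and the preceding paragraphs.
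\end{proof}

We keep this notation. Call a type \textbf{tight} if $D^1_v(x)$ contains a nonzero tight character when $v$ has that type. By irreducibility, all elements of $D^1_v(x)$ are then tight. Type $0$ is tight. If type $1$ is also tight, then $R$ is elementary abelian by Lemma~\ref{lem:tight}.

\begin{lem}\label{lem:round}
Let $y$ have type $0$ and let $v,w\in N(y)$ be distinct. Then $D^2_u\subseteq D^2_v+D^2_w$ for all $u\in N(y)$.
\end{lem}

\begin{proof}
Let $g\in Q(y)$ be annihilated by $D^2_v+D^2_w$, and let $Z$ be the set of $u\in N(y)$ such that $D^2_u$ annihilates $g$. We must show that $Z=N(y)$. Suppose $u\notin Z$, and let $w_1,w_2\in Z$ be distinct.

If $X\in D^2_u$ is $2$-stable towards $w_1$ or $w_2$, then $X\in D^2_{w_1}+D^2_{w_2}$ as in (\ref{eq:spread}), so $X(g)=0$. By Lemma~\ref{lem:structure}(iii), these characters span $D^2_u$ modulo $D^1_u$. So $g$ acts nontrivially on $N(u)$.

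Choose $t\in\Gamma_u$ with $tw_1=w_2$. If $X\in D^2_u$ is $2$-stable towards $w_1$, then $tX$ is $2$-stable towards $w_2$, and so $((t-1)X)(g)=0$. By (\ref{eq:pairing}), $((g\inv-1)\chi)(t)=0$, where $\chi$ is the leading character of $X$. By Lemmas~\ref{lem:structure}(iii) and~\ref{lem:tight}, $(g\inv-1)\chi$ runs through all of $D^1_y(u)$. Hence $t\in\Phi(\Gamma_u)$.

So for every $u\notin Z$, the set $Z$ lies in one orbit of $\Phi(\Gamma_u)$. Put $f=|\Phi(R)|\le q_0/2$. Then $|Z|\le f$. Counting triples and using $2$-transitivity, we find exactly $f-1$ points $u$ for which $v$ and $w$ lie in one orbit of $\Phi(\Gamma_u)$. Thus $q_0+1\le2f-1$, a contradiction.
\end{proof}

\subsection{Relays of level four}\label{sec:bound}

\begin{lem}\label{lem:short}
Let $\psi$ be a relay of length $r$ with $\psi_{1,1}$ tight.
\begin{enumerate}[(i)]
\item If both types are tight and $\psi$ has level $2$, then $\psi_{2,2}$ is not $1$-stable towards $x_3$. In particular $r\ne3$.
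\item Suppose that $R$ is elementary abelian, $n\ge6$, $\psi$ has level $3$ and $\psi_{3,4}$ is a character. Then $(z-1)\psi_{3,4}$ is nonzero on $Q[3,5]$ for some $z\in Q[4,r]$. In particular $r\neq4$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose $X=\psi_{2,2}$ is $1$-stable, and let $t\in\Gamma_{x_3}$ move $v=x_1$. By (\ref{eq:spread}), $tX-X\in D^1_v+D^1_{tv}$. Since $D^2_v\cap D^2_{tv}=0$, it follows that $X\in D^1_v$, which is false.

(ii) By (\ref{eq:spread}), the group $L=Q[2,4]$ acts trivially on $N(v)$ for every $v\in N(x_3)$. So $L$ is normal in $G(x_3)$. Let $\eta$ be the common restriction of $\psi_{2,2}$ and $\psi_{3,4}$ to $L$. It is fixed by $Q(x_2)$, so it vanishes on $L\cap K(x_1')\cap K(x_0')$ for every arc $(x_3,x_2,x_1',x_0')$. As $n\ge6$, there is $g\in Q[1,6]$ with $\eta(g)\ne0$.

Suppose the conclusion fails. Choose $z\in Q[4,r]$ with $v=zx_2\ne x_2$, and put $\lambda=z\eta$. Then $\lambda(g)=\eta(g)$, and $(z'-1)\lambda$ vanishes on $L\cap K(x_5)$ for all $z'\in Q[4,r]$. The group $Q(v)$ fixes $\lambda$, and it contains an element $h$ taking $(x_4,x_5)$ to $(x_2,x_1)$. So $(z'-1)\lambda$ vanishes on $L\cap K(x_1)$ for all $z'\in hQ[4,r]h\inv$. Choose such a $z'$ with $z'v=x_4$. Then $(z'z\eta)(g)=\lambda(g)\ne0$. But $z'zx_2=x_4$, so $z'z\eta$ vanishes on $L\cap K(x_5)\cap K(x_6)$, which contains $g$.
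\end{proof}

\begin{prop}\label{prop:seven}
We have $n\le7$. If $R$ is elementary abelian, then $n\le5$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:exists} there is a relay $\psi$ of level $4$; choose one whose length $r$ is minimal. We proceed in five steps.

\medskip
\emph{Step 1. No character has depth $d$ with $5\le d<r$, and none has depth $4$ if $R$ is elementary abelian. For every relay $\varphi$ of length at most $r$, the character $\varphi_{1,1}$ is tight.}

The first assertion follows from minimality. A character of depth $4$ gives a relay $\varphi$ of level $3$ and length $4$. Then $\varphi_{1,1}$ is $3$-stable, hence tight because $n\ge6$, and $\varphi_{3,4}=\varphi$. So the second assertion follows from Lemma~\ref{lem:short}(ii). For a general $\varphi$ of length at most $r$, it now follows that $\varphi_{1,1}$ is $4$-stable, and is $3$-stable if $R$ is elementary abelian. In either case Lemma~\ref{lem:tight} applies.

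\medskip
\emph{Step 2. If $x$ has tight type, then no character of $Q(x)$ has depth $3$. For every relay $\varphi$ of level $2$ and length at most $r$, the character $\varphi_{2,2}$ is $2$-stable towards the next vertex of its arc.}

A character of depth $3$ would give a relay of level $2$ and length $3$ whose type differs from that of $x$. Both types would then be tight, contrary to Lemma~\ref{lem:short}(i). If $R$ is elementary abelian, the second assertion now follows from Step~1. Otherwise $n\ge8$, type $1$ is not tight, $\varphi$ has type $0$, and $\varphi_{2,2}$ is $4$-stable. By Lemma~\ref{lem:structure}(iii) there is a $2$-stable character $X$ with the same leading character. Then $\varphi_{2,2}-X$ has depth at most $1$ and is $4$-stable, so it is tight. Since type $1$ is not tight, it is zero.

\medskip
By Step~2 and Lemma~\ref{lem:extend}(ii), $\psi_{3,4}$ is a character. For $z\in Q[4,r]$ put $Y_z=(z-1)\psi_{3,4}$. This is a character of $Q[3,4]$ that vanishes on $Q[3,r]$. Let $m\ge4$ be least such that every $Y_z$ vanishes on $Q[3,m]$.

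\medskip
\emph{Step 3. Either $m=4$, or $m=6$ and type $1$ is not tight.}

We first show that $Y_z$ is $Q(x_3)$-invariant. Let $a\in Q[0,3]$. Since $\psi_{2,2}$ is a character of $Q(x_2)$, the character $(a-1)\psi_{3,4}$ vanishes on $Q[2,4]$. So it is the restriction of an element of $D^1_{x_2}(x_3)$. That element is tight, whence $(z-1)(a-1)\psi_{3,4}=0$. The commutator of $a$ and $z$ lies in $Q[3,4]$, so $a$ and $z$ commute in their action on characters of $Q[3,4]$. Thus $aY_z=Y_z$. As $Q(x_3)=Q[0,3]Q[3,4]$, the invariance follows.

If $m\ge5$, some $Y_z$ is therefore a relay of level $m-4$ and length $m-3$ on the arc $(x_m,\dots,x_3)$. Minimality of $r$ gives $m\le7$. If $m$ is odd, then both types are tight and $R$ is elementary abelian. This contradicts Lemma~\ref{lem:short}(ii), applied to $Y_z$ if $m=7$ and to $\psi$ if $m=5$. If $m=6$, then type $1$ is not tight, by Lemma~\ref{lem:short}(i) applied to $Y_z$.

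\medskip
\emph{Step 4. We have $m\ne6$.}

Suppose $m=6$. Then there is no relay of type $1$ and length at most $r$, and $y=x_4$ has type $0$. Let $L\le Q(y)$ be the common kernel of all the spaces $D^2_u(y)$. It is normal in $G(y)$, the quotient $Q(y)/L$ is abelian, and Lemma~\ref{lem:round} gives $Q[2,6]\le L\le Q[3,5]$. Let $\xi$ be the restriction of $\psi_{3,4}$ to $L$.

By Lemma~\ref{lem:structure}(iii), each $Y_z$ agrees on $Q[3,5]$ with an element of $D^2_{x_5}(y)$. After adding an element of $D^1_{x_5}(y)$, we get agreement on $Q[3,4]$. So $Y_z$ vanishes on $L$, and $\xi$ is invariant under $Q[3,4]Q[4,r]=Q(y)$. Therefore
\[
B(g,h)=\xi([g,h])\qquad(g,h\in Q(y))
\]
is a homomorphism in each variable. It vanishes when $g,h\in Q[3,4]$, because $\psi_{3,4}$ is a character. It also vanishes when $g,h\in Q[4,r]$, because $\xi$ agrees with $\psi$ on $L\cap Q[4,r]$.

Fix $t\in Q[5,r]$. The character $\eta=(t-1)\xi$ of $L$ is $Q(y)$-invariant, and it vanishes on $Q[2,r]$ because $\psi$ has level $4$. Let $m'\ge6$ be least such that $\eta$ vanishes on $Q[2,m']$. If $m'\ge7$, then the restriction of $\eta$ to $Q[2,6]$ is a relay of level $m'-6$ and length $m'-2<r$ on the arc $(x_{m'},\dots,x_2)$. Its type is $0$ and its level is at most $3$, so $m'=8$. Hence $\eta$ agrees on $Q[2,6]$ with a character $X$ of $Q(x_6)$ that is $2$-stable towards $x_5$: use Step~2 if $m'=8$, and take $X=0$ if $m'=6$.

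Let $g\in Q[3,r]$ and $h\in Q[2,5]$. Then $h\inv ghg\inv\in Q[2,6]$, and
\[
\eta(h\inv ghg\inv)=((h-1)X)(g)=0,
\]
because $g\in Q[4,6]$. Since also $B(g,h)=0$, we obtain $B(t\inv gt,t\inv ht)=0$. Now $t$ normalizes both $Q[4,r]$ and $Q[4,5]=Q[2,5]Q[4,r]$. It follows that $B(t\inv gt,\,\cdot\,)$ vanishes on $Q[4,5]$. As $t$ and $g$ were arbitrary, $B(z,\,\cdot\,)$ vanishes on $Q[4,5]$ for every $z$ in the normal closure $E$ of $Q[3,r]$ in $Q[5,r]$.

Suppose $E\ne Q[4,r]$. Then $Q[4,r]/E$ is a nontrivial normal subgroup of the finite $p$-group $Q[5,r]/E$, so it has a nonzero invariant character. This is a relay of type $1$ on $(x_3,\dots,x_r)$, which is impossible. So $E=Q[4,r]$. This says that every $Y_z$ vanishes on $Q[3,5]$, contrary to $m=6$.

\medskip
\emph{Step 5. We have $m\neq4$.}

Suppose $m=4$. By Lemma~\ref{lem:short}(ii), $R$ is not elementary abelian. So $n\ge8$ and $y=x_4$ has type $0$. Put $v=x_3$ and $w=x_5$. By Lemma~\ref{lem:extend} and Step~1, $Y=\psi_{4,4}$ is a character in $D^4_v\setminus D^3_v$ that is $4$-stable towards $w$. By Step~2 and Lemma~\ref{lem:round}, the space
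\[
W=\sum_{u\in N(y)}D^3_u=D^2_v+D^2_w
\]
is $G(y)$-invariant. The coset $Y+W$ is fixed by $\Gamma_v$ and by $\Phi(\Gamma_w)$. The first group is transitive on $N(y)\setminus\{v\}$ and the second moves $v$. So some $g\in G(y)$ with $gv=w$ fixes $Y+W$. Write $gY-Y=X_v+X_w$ with $X_v\in D^2_v$ and $X_w\in D^2_w$. Then
\[
Y+X_v=gY-X_w\in D^4_v\cap D^4_w=0,
\]
although $Y\notin D^3_v$. This contradiction completes the proof.
\end{proof}

It remains to pass from the groups $Q[i,j]$ to the full stabilizers of arcs.

\begin{prop}\label{prop:infinite}
Under Hypothesis~\ref{hyp}, the number $n$ cannot be finite.
\end{prop}

\begin{proof}
Take an arc as in Lemma~\ref{lem:exists}. Put $\Gamma=\Gamma(x_0,x_1)$, $V=\Gamma/\Phi(\Gamma)$ and $A=G(x_0,\dots,x_{n+1})$. The group induced by $Q[1,n+1]$ on $N(x_0)$ is a proper subgroup of $\Gamma$, and it is normal in $P(x_0,x_1)$ by (\ref{eq:full}). By irreducibility it lies in $\Phi(\Gamma)$.

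Let $\Omega$ be the set of $\Phi(\Gamma)$-orbits on $N(x_0)\setminus\{x_1\}$, and let $\Omega'=N(x_{n+1})\setminus\{x_n\}$. The group $Q[1,n]$ is transitive on $\Omega'$, and its point stabilizer $Q[1,n+1]$ is trivial on $\Omega$. So $V$, acting on the first coordinate, is regular on the set $O$ of $Q[1,n]$-orbits on $\Omega\times\Omega'$. The group $J=A/Q[1,n]$ acts on $O$ by affine maps. It is transitive, because $n+3\le10$.

Since $R$ and $U$ are regular, the actions on $N(x_1)$ and $N(x_2)$ embed $J$ in $P_0/R\times P_1/U$. So $J$ has a normal $p$-complement. This complement fixes a point of the affine space $O$, and being normal, it fixes all of $O$. Thus $J$ induces a $p$-group on $V$. By (\ref{eq:full}) and irreducibility, $|V|=p$ and $P(x_0,x_1)$ centralizes $V$. Moreover $p$ divides $|J|$.

If $x_0$ has type $0$, then Lemma~\ref{lem:structure}(ii) gives $q_1=2$, with $R$ cyclic of order at most $4$. Each local action is then $\Sym(3)$ or $\mathrm{AGL}_1(5)$, and so $J=1$, a contradiction. Hence $x_0$ has type $1$, and by symmetry so has $x_{n+1}$. Then $q_1=p$ and $P_1=U$, so $p$ divides $|P_0:R|$. By Lemmas~\ref{lem:structure}(ii) and~\ref{lem:finite}(iii)(a) we have $\Phi(R)=1$. Therefore $n\le5$.

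Now $n+5\le10$, so $A'=G(x_0,\dots,x_{n+3})$ is transitive on
\[
(N(x_0)\setminus\{x_1\})\times(N(x_{n+3})\setminus\{x_{n+2}\}),
\]
where it must induce $U\times U\cong C_p^2$. The subgroup $Q[1,n+2]$ acts trivially on this set, and $A'/Q[1,n+2]$ embeds in $P_0/R$ as before. This is impossible, because $P_0/R$ has cyclic Sylow $p$-subgroups.
\end{proof}

\subsection{Trees with arbitrary degrees}

We now drop Hypothesis~\ref{hyp}, and put $q=\max(q_0,q_1)$. For a $1$-arc $a=(u',u)$, the \textbf{half-tree} $T_a$ consists of the vertices closer to $u$ than to $u'$. We regard it as a rooted tree whose \textbf{layer} $i$ is the set of its vertices at distance $i$ from $u$. Its \textbf{rigid stabilizer} is the subgroup of $G$ fixing every vertex outside $T_a$.

\begin{defn}
Let $j\ge1$. A \textbf{$j$-link} of \textbf{memory} $r$ is a partition of layer $j+1$ of a half-tree $T_{(u',u)}$ into at least two classes, such that each class contains a child of every vertex of layer $j$, and such that the partition is preserved by the stabilizer of some $r$-arc beginning with $(u,u')$.
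\end{defn}

\begin{lem}\label{lem:links}
For each $j\ge1$ there is a constant $c=c(j,q)$ with the following property. If $s\ge c$ and $G$ is locally $s$-arc-transitive but not locally $(s+1)$-arc-transitive, then $G$ has a $j$-link of memory at most $c$.
\end{lem}

\begin{proof}
Let $a$ be a $1$-arc and let $M$ be a normal subgroup of finite index in $G(a)$. For $i\le s-2$, call layer $i$ of $T_a$ \emph{bad} for $M$ if $M(z)$ is intransitive on the children of $z$, where $z$ is in layer $i$. This does not depend on $z$. The number of $M$-orbits on a layer is at most $|G(a):M|$, never decreases from one layer to the next, and at least doubles after a bad layer. So there are at most $b=\log_2|G(a):M|$ bad layers.

Suppose that some layer $i\ge jb$ is bad. Then some bad layer $i'\le i$ is immediately preceded by $j$ layers that are not bad. Take $u$ in layer $i'-j$. The $M$-orbits partition the descendants of $u$ in layer $i'+1$, and this partition is preserved by $G(a)\cap G(u)$. It is a $j$-link of memory $i'-j+1\le i$.

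We use this observation twice. Let $(w_0,\dots,w_s)$ be an arc whose stabilizer is intransitive on $N(w_s)\setminus\{w_{s-1}\}$. For $a=(w_1,w_2)$ and $M=K(w_1)$, layer $s-2$ is bad. So if $s-2\ge j\log_2q!$, there is a $j$-link of memory at most $s$.

Now take a $j$-link whose memory $r$ is minimal, with corresponding arc $(z_0,\dots,z_r)$, and suppose $r\ge2$. Let $a=(z_0,z_1)$, and let $M$ be the kernel of the action of $G(a)$ on the partitioned layer. Layer $r-2$ of $T_a$ is bad for $M$, since otherwise
\[
G(z_0,\dots,z_{r-1})=M(z_{r-1})\,G(z_0,\dots,z_r)
\]
would preserve the link. By the observation and the minimality of $r$, we get $r-2<j\log_2((q^{j+1})!)$.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that $G$ is boundary-$2$-transitive and that some half-tree has nontrivial rigid stabilizer. Then $G$ has no $j$-link when $j$ is large.
\end{lem}

\begin{proof}
Let $M\ne1$ be the rigid stabilizer of $T_a$, where $a=(y',y)$; it is normal in $G(a)$. Take $1\ne g\in M$ and a descending ray $(v_0,v_1,\dots)$ in $T_a$ with $gv_0=v_0$ and $gv_1\ne v_1$. For $i\ge1$ put $H_i=G(v_i,gv_i)$. The finite orbits $H_iy'$ decrease, so they are constant for $i\ge i_0$, say. For such $i$,
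\[
G(v_i,gv_{i+1})=G(v_i,gv_{i+1},y')\,H_{i+1}.
\]
The left side is transitive on the children of $v_i$, and $H_{i+1}$ fixes $v_{i+1}$. So $G(v_i,gv_{i+1},y')$ is transitive on these children. If $h$ belongs to this group, then $hg\inv h\inv g$ lies in $M$ and takes $v_{i+1}$ to $hv_{i+1}$. Thus the children of $v_i$ lie in one $M$-orbit.

Suppose there is a $j$-link. After translating it, we may assume that its half-tree contains $T_a$ and has its root outside $T_a$, at distance $1$ or $2$ from $y$. Then $M$ preserves the link. It also fixes all children of a vertex of layer $j$ outside $T_a$, so it preserves each class. If $j$ is large, layer $j$ contains some $v_i$ with $i\ge i_0$. The children of $v_i$ then lie in a single class, contrary to the definition of a link.
\end{proof}

Reid \cite{R2} proved that a boundary-$2$-transitive group with trivial rigid stabilizers has a prosoluble open subgroup. We need the following sharper restriction. The first step of its proof is a form of Willis's tidying procedure \cite{Wi}.

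\begin{lem}\label{lem:prop}
Suppose that $G$ is boundary-$2$-transitive and that every half-tree has trivial rigid stabilizer. Then $q_0$ and $q_1$ are powers of the same prime.
\end{lem}

\begin{proof}
Let $H=G(x_0,x_1)$ for adjacent $x_0,x_1$. For a line $(x_i)_{i\in\mathbb Z}$ through them, put $U^-=\bigcap_{i\le0}K(x_i)$ and $U^+=\bigcap_{i\ge1}K(x_i)$. The groups induced by $Q[i+1,i+k]$ on $N(x_i)$ decrease with $k$, and $G$ has only two orbits on arcs of each length. So these groups are constant for $k\ge k_0$, with $k_0$ independent of $i$. By Lemma~\ref{lem:product} and compactness, $Q[-k_0,k_0]\subseteq U^-U^+$. Let $H_0$ be the core of $Q[-k_0,k_0]$ in $H$, an open normal subgroup. Since $H$ is transitive on the lines through $(x_0,x_1)$, we have $H_0\subseteq U^-U^+$ for every such line.

We claim that $H_0$ centralizes every chief factor $V=M_1/M_2$ of $H$, where $M_1$ and $M_2$ are open normal subgroups. The group $H$ is faithful on $T_{(x_0,x_1)}$. So for some $l$, the kernel $A_0$ of the action of $M_1$ on layer $l$ maps onto $V$, while the kernel of its action on layer $l+1$ maps trivially. List layer $l$ in lexicographic order as $w_1,\dots,w_e$, and let $A_i\le A_0$ be the subgroup fixing all children of $w_1,\dots,w_i$. For a line through $w_i$, the group $U^+$ preserves $\{w_1,\dots,w_{i-1}\}$. So it normalizes $A_{i-1}$ and $A_i$, and it centralizes $A_{i-1}/A_i$. The last nontrivial image of an $A_i$ in $V$ is therefore a subgroup $V'\neq1$ centralized by some $U^+$. Now apply the same argument to the opposite half-tree, taking the first proper image. This gives a proper normal subgroup $V''$ of $V$ such that some $U^-$ centralizes $V/V''$.

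For $h\in H$ we have $H_0\subseteq U^-(hU^+h\inv)$. So conjugation by $H_0$ fixes each element of $hV'h\inv$ modulo $V''$. These elements generate $V$, whence $[H_0,V]\le V''$. As $V$ is a chief factor, $[H_0,V]=1$, as claimed.

It follows that $H_0$ is pronilpotent. Let $S$ be a nontrivial Sylow pro-$p$ subgroup of $H_0$, for some prime $p$. For $g\in G$, the open subgroup $gSg\inv\cap H_0$ of $gSg\inv$ lies in $S$. So all conjugates of $S$ are commensurable. There are only countably many of them, because $H$ normalizes $S$. Hence the normal subgroup of $G$ that they generate is a countable union of left cosets of $S$. This normal subgroup is transitive on $\partial T$, so by Baire's theorem some $S$-orbit on $\partial T$ has nonempty interior. There is then a vertex $z$ such that $S(z)$ is transitive on the $q_0q_1$ grandchildren of $z$. Thus $q_0q_1$ is a power of $p$.
\end{proof}

\subsection{Proofs of main theorems}\label{sec:proofs}

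\begin{proof}[Proof of Theorem~\ref{thm:ten}]
The type-preserving subgroup satisfies Hypothesis~\ref{hyp}. By Proposition~\ref{prop:infinite} we have $n=\infty$, so this subgroup is boundary-$2$-transitive.
\end{proof}

Recall that the Chabauty space of closed subgroups of $\Aut(T)$ is compact and metrizable. Meeting a given compact open set is a clopen condition in this space (see \cite[\S2]{CR}). So the group induced by $G(x)$ on a given ball about $x$ is a locally constant function of $G$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem fails for $T$. Then there are closed type-preserving groups $G_k$ and integers $s_k\to\infty$ such that $G_k$ is locally $s_k$-arc-transitive but not locally $(s_k+1)$-arc-transitive. We may assume that $G_k$ converges to a closed subgroup $G$. Then $G$ is type-preserving and locally $s$-arc-transitive for all $s$, so it is boundary-$2$-transitive.

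Fix $j$. By Lemma~\ref{lem:links}, for large $k$ the group $G_k$ has a $j$-link of memory at most $c(j,q)$. We may take the root of its half-tree to be one of two fixed adjacent vertices. The existence of such a link depends only on the action of the stabilizer of the root on a ball of radius $j+1+c(j,q)$. So $G$ has a $j$-link, and this holds for every $j$.

By Lemma~\ref{lem:rigid}, all rigid stabilizers of half-trees in $G$ are trivial. By Lemma~\ref{lem:prop}, $q_0$ and $q_1$ are powers of the same prime. But then Theorem~\ref{thm:ten} gives $s_k\le9$ for all $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Ordered pairs of points from different blocks of $S(x,k)$ correspond to $2k$-arcs with midpoint $x$. So (i) implies (ii). If (ii) holds, then $\langle G(x),G(y)\rangle$ is transitive on each type, and $G$ is locally $2k$-arc-transitive. Then (i) follows from Theorem~\ref{thm:main}. The stabilizers of a vertex in $G$ and in its $k$-closure induce the same group on the ball of radius $k$ about that vertex. So (ii) holds for one of these groups exactly when it holds for the other, which gives the equivalence with (iii). Finally, (ii) is an open condition on $G$.
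\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
The group of all lifts to $T$ of automorphisms of $\Lambda$ is locally $s(T)$-arc-transitive. By Theorem~\ref{thm:main} it is locally $s$-arc-transitive for every $s$, and hence so is $\Aut(\Lambda)$. Suppose $\Lambda$ has a cycle of length $s$. Then some $s$-arc ends where it starts, while changing its last vertex gives an $s$-arc that does not. These two arcs start at the same vertex but lie in different orbits, a contradiction.
\end{proof}

\end{document}
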